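\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumitem,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathfrak{e}}
\renewcommand{\div}{{\rm div}\,}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Optimal mixing at fixed cost]{Optimal mixing at fixed cost for the\\
continuity equation with $BV$ velocity field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how well two fluids on the two-dimensional torus can be mixed by a
divergence-free velocity field whose gradient has norm at most $K$ in $L^1$.
We prove that the largest proportion of each fluid that can be placed in every
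ball of radius $\eps$ is of order $K^4/|\log\eps|^2$ as $\eps\to0$, up to powers
of $\log K$. Thus, for a small proportion $\kappa$, the exponential law
conjectured by Bressan is to be replaced by the Gaussian law
$\eps\approx\exp(-K^2/\sqrt\kappa)$. The upper bound follows from a regularity
estimate for sets transported by $BV$ fields: outside a set of measure about
$K/\sqrt\lambda$, the mean oscillation at scale $\eps$ is at most
$\lambda/|\log\eps|$. Our construction shows that both the modulus and the power
of $\lambda$ are optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the continuity equation on the torus
$\T^2=\R^2/\mathbb Z^2$,
\begin{equation}\label{e:CE}
\left\{\begin{array}{l}
\partial_t\rho+\div(u\rho)=0\\
\rho(0,\cdot)=\mathbf 1_A\,,
\end{array}\right.
\end{equation}
where $u:[0,1]\times\T^2\to\R^2$ is divergence free. It describes the stirring of
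two fluids which initially fill $A$ and its complement. The \emph{cost} of $u$ is
\[
\int_0^1\!\!\int_{\T^2}|\nabla u|\,dx\,dt\,,
\]
where $|\cdot|$ is the Euclidean norm, and the inner integral is a total variation
if $u(t,\cdot)$ is only $BV$. By the theory of DiPerna--Lions \cite{DL} and
Ambrosio \cite{A}, a field of finite cost has a unique measure-preserving flow.
This flow transports $\rho$ and is stable under approximation of $u$.

How much regularity does $\rho$ keep? For Lipschitz fields the question is settled
by Gr\"onwall's lemma. Below this class, Alberti, Crippa and Mazzucato \cite{ACM}
showed that all fractional Sobolev regularity can disappear at once. If
$\nabla u\in L^p$ with $p>1$, regularity of logarithmic order survives
\cite{CDL,Leger,BN}. The mixing scale then decays at most exponentially, and this
rate is attained \cite{ACM2,YZ}.

The case $p=1$ is different. Following Bressan \cite{B}, let $A$ be the lower half
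of the torus, and say that $u$ \emph{mixes to scale $\eps$ with proportion
$\kappa$} if
\[
\kappa\le\fint_{B(x,\eps)}\rho(1,\cdot)\le1-\kappa\qquad\text{for every }x\in\T^2 .
\]
Throughout the paper we write $N=|\log\eps|$. Bressan conjectured that this
requires a cost of at least $c(\kappa)N$. That bound is true for special classes
of fields \cite{HSSS,C}, but Bou-Rabee and Cooperman \cite{BC} have recently
disproved the conjecture, with fields of cost $O(N/\log N)$. To our knowledge, the
only explicit lower bound for general fields is that of Huysmans and Said
\cite{HS}, in which $1/\eps$ is estimated by a tower of exponentials whose height
grows with the cost.

The problem relates three quantities: the cost, the scale and the proportion. We
solve it in the regime of regularity theory, in which the cost is fixed and the
scale tends to zero. Let $\kappa^*(\eps,K)$ be the supremum of the proportions with
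which a smooth divergence-free field of cost at most $K$ can mix to scale $\eps$.

\begin{theorem}\label{t:main}
There is a constant $C$ such that, for every $K\ge C$,
\[
\frac{K^4}{C(\log K)^4}\le\liminf_{\eps\to0}\kappa^*(\eps,K)|\log\eps|^2
\le\limsup_{\eps\to0}\kappa^*(\eps,K)|\log\eps|^2\le CK^4(\log K)^8 .
\]
\end{theorem}

The obvious way to spread a drop of area $\kappa$ is to split it in four, move the
pieces apart, and repeat. Each generation costs about $\sqrt\kappa$, which gives
only $\kappa N^2\approx K^2$. To reach $K^4$ we proceed in two steps.
\begin{enumerate}[leftmargin=*,label={\bf Step \arabic*.}]
\item A thin shear layer of strength about $K$ sweeps through the fluid. A flat drop
can travel with the layer at an additional cost which is about $K$ times smaller than
the usual one. A single layer carries drops of many different sizes.
\item The shear of Step~1 is replaced by a fine array of copies of the whole
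construction, which produce the same shear on average. The shear is therefore paid
for only once, although the replacement is iterated many times.
\end{enumerate}
The idea of letting one sweeping shear line serve many scales is that of
\cite{BC}. The new points are the flow that carries the drops and the replacement
argument, which applies to shears of variable direction.

The upper bound in Theorem~\ref{t:main} is a consequence of a regularity estimate.
Set
\[
\osc_\eps(x)=\Big(\fint_{B(x,\eps)}|\rho(1,y)-\rho(1,x)|^2\,dy\Big)^{1/2}.
\]

\begin{theorem}\label{t:reg}
Let $u\in L^1([0,1];BV(\T^2))$ be divergence free, with cost at most $K$, where
$K\ge1$. Let $A$ be any set of finite perimeter. If $\eps<1/10$ and
$2\le\lambda\le\sqrt N/\log N$, then
\[
\Big|\Big\{x:\ \osc_\eps(x)>\frac{\lambda}{|\log\eps|}\Big\}\Big|
\le CK\,\frac{(\log\lambda)^2}{\sqrt\lambda}+C\Per(A)\,\eps^{1/4},
\]
where $C$ is an absolute constant.
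\end{theorem}

The proof does not use maximal functions or singular integrals. Around a typical
particle of one fluid we build a shrinking convex set which the other fluid can
hardly enter. As in \cite{HS}, we select a range of scales in which mollification
barely changes the $L^1$ norm of $\nabla u$.

Some comments on the two statements are in order.
\begin{enumerate}[leftmargin=*,label=(\arabic*)]
\item The fields of Theorem~\ref{t:main} satisfy
$\osc_\eps\ge cK^2(\log K)^{-2}/|\log\eps|$ everywhere. Hence in
Theorem~\ref{t:reg} neither the modulus $1/|\log\eps|$ nor the exponent $1/2$ of
$\lambda$ can be improved.
\item If $u$ mixes with proportion $\kappa$, then $\osc_\eps\ge\sqrt\kappa$
everywhere. Theorem~\ref{t:reg} with $\lambda=CK^2(\log K)^4$ therefore gives the
upper bound in Theorem~\ref{t:main}. For large $K$ it also gives the
non-asymptotic bound
\[
\eps\ge\exp\big(-CK^2(\log K)^4/\sqrt\kappa\,\big)\qquad\text{whenever }\kappa\le K^{-5}.
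\]
\item For fixed $\kappa$ and small $\eps$, the largest admissible $\lambda$ shows
that the cost is at least $cN^{1/4}/(\log N)^3$. In the plane this replaces the
tower of \cite{HS} by a single exponential. We do not determine the optimal cost in
this other regime.
\end{enumerate}

Section~\ref{s:carrier} describes the flow that carries a drop. The lower bound of
Theorem~\ref{t:main} is proved in Section~\ref{s:constr}. Theorem~\ref{t:reg} is
proved in Section~\ref{s:reg}, which is independent of the preceding two.
Appendix~\ref{s:app} contains an elementary rearrangement lemma. We write
$X\lesssim Y$ if $X\le CY$ with $C$ absolute. The field with stream function $\psi$
is $(\partial_2\psi,-\partial_1\psi)$, and $\psi_{ij}=\partial_i\partial_j\psi$.

\section{A flow that carries a drop}\label{s:carrier}

For $c\in\{1/3,2/3\}$ put $s_{1/3}=-5$ and $s_{2/3}=5$. Fix a smooth convex function
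$a$ with $a(s)=s_+$ for $|s|\ge10$ such that, for both values of $c$,
\begin{itemize}
\item $a'=c$ for $|s-s_c|\le1$;
\item $|a'-c|=\frac1{10}\exp\big(-1/(|s-s_c|-1)\big)$ for $1<|s-s_c|\le2$;
\item $a''>0$ for $2\le|s-s_c|\le3$.
\end{itemize}
Let $0<\zeta\le1$. The field $(a'((x_2+t)/\zeta),0)$ is a shear layer of thickness
$20\zeta$ which descends with unit speed. In the frame moving with velocity $(c,-1)$
it is steady, with stream function
\[
\Psi^0=\zeta a(x_2/\zeta)-cx_2-x_1 .
\]
We open the layer and bring the fluid to rest in a rectangle inside it.

Let $\chi$ be a cut-off equal to $1$ for $|x_2-s_c|\le2$ and to $0$ for
$|x_2-s_c|\ge3$. Let $m_0$ be a compactly supported cut-off equal to $1$ on $[-2,2]$,
with $|m_0'|\le1/100$, and put $m=\zeta+(1-\zeta)m_0$. For a small constant $b_0$,
choose $\beta\in C_c^\infty(-1,1)$ with $|\beta|\le2b_0$ such that $\beta(x_1)=x_1$ for
$|x_1|\le b_0$, $\beta'$ is strictly decreasing in $|x_1|$ on $[b_0,2b_0]$, and
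$\beta'\le1/2$ for $|x_1|\ge2b_0$. Set
\[
\Psi=m(x_1)\,a(s)-cx_2-x_1+\chi(x_2)\beta(x_1),\qquad s=x_2/m(x_1).
\]
Then $\Psi=\Psi^0$ outside a fixed compact set. Moreover $\Psi$ has a constant value
$\xi_0$ on $[-b_0,b_0]\times[s_c-1,s_c+1]$. We call this rectangle the \emph{pocket}.

\begin{lemma}\label{l:carrier}
The following holds uniformly in $\zeta$.
\begin{enumerate}[label=(\roman*)]
\item We have $\Psi_{22}\ge0$ and
\begin{equation}\label{e:hess}
\nabla^2\Psi=\Psi_{22}\,(-p,1)\otimes(-p,1)+b\,e_1\otimes e_1 ,
\end{equation}
where $p$ and $b$ are bounded and supported in a fixed compact set, and
$\int(p^2\Psi_{22}+|b|)\,dx\lesssim1$.
\item For $\xi\ne\xi_0$ the set $\{\Psi=\xi\}$ is a single trajectory, which crosses the
layer upwards. It spends a time $\lesssim1+|\xi-\xi_0|^{-1}$ in the above compact sets,
and $\Var p\lesssim1$ along it.
\item The total shear $\Gamma(\xi)=\int\Psi_{22}\,dt$ along this trajectory equals $1$ for
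large $|\xi|$, and
\[
\Gamma(\xi)\lesssim\log^2\big(2+|\xi-\xi_0|^{-1}\big),\qquad\int(\Gamma-1)\,d\xi=0 .
\]
The function $\Gamma-1$ converges in $L^1$ as $\zeta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Psi_{22}=a''/m+\chi''\beta$. For small $b_0$ this is nonnegative, and bounded
below where $\chi'\beta'\ne0$. For $|x_1|\le2$ take $p=-\chi'\beta'/\Psi_{22}$ and
$b=\chi\beta''-p^2\Psi_{22}$. For $|x_1|\ge2$ take $b=m''(a-sa')$ and $p=sm'$, cut off in
$10\le|s|\le11$. This proves (i), and $p$ is a Lipschitz function of $(x_1,s)$.

The equations of motion are
\begin{equation}\label{e:motion}
\dot x_1=a'(s)-c+\chi'\beta,\qquad m\dot s=1-m'(a-cs)-\chi\beta' .
\end{equation}
For $|s|\le11$ the variable $s$ is nondecreasing, and $\dot x_1$ is zero or has the sign
of $s-s_c$. Thus, in a bounded set of the $(x_1,s)$ plane, trajectories have bounded
length. Outside the box $\{|x_1|\le1,\ |x_2-s_c|\le2\}$ we have either $m\dot s\ge1/2$, or
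$m=1$ and $|\dot x_1|\gtrsim1$. This region contributes $O(1)$ to the time and to $\Gamma$.

In the box, $\Psi-\xi_0=f(x_2)-g(x_1)$ with $g=x_1-\beta$, $|f|\lesssim|f'|$ and
$|g|\lesssim g'$. Hence the speed is $\gtrsim|\xi-\xi_0|$. Every trajectory with $\xi\ne\xi_0$
therefore comes from far below, where $\Psi$ is affine, and (ii) follows. Furthermore
$f''\lesssim\Lambda^2(|f'|+e^{-\Lambda})$ for every $\Lambda\ge2$. Since
$\int|f'|\,dt=\int|\dot x_1|\,dt\lesssim1$, the choice $e^{-\Lambda}\approx|\xi-\xi_0|$ gives the
bound on $\Gamma$.

By the coarea formula, $\int(\Gamma-1)\,d\xi=\int\partial_2^2(\Psi-\Psi^0)\,dx=0$. Finally,
in the time variable $dt/m$, both \eqref{e:motion} and the integrand of $\Gamma$ depend
smoothly on $\zeta\in[0,1]$. Dominated convergence gives the last assertion.
\end{proof}

The fluid passing near the pocket receives a shear $\Gamma\ne1$. We shall compensate for
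this by means of the following consequence of (iii). For every small $\delta>0$ there is
$F\in C_c^\infty(\R)$ such that, for all sufficiently small $\zeta$,
\begin{equation}\label{e:F}
\|F''\|_{L^\infty}\lesssim|\log\delta|^2,\qquad\|F''\|_{L^1}\lesssim1,\qquad
\|\Gamma-1-F''\|_{L^1}\lesssim\delta .
\end{equation}
To obtain $F''$, set the limit of $\Gamma-1$ equal to zero within distance $\delta^2$ of
$\xi_0$, and mollify. Restore the zero mean by a bump of mass $O(\delta)$. Then cancel the
first moment by two distant bumps of masses $\pm\delta$.

\section{Proof of Theorem~\ref{t:main}}\label{s:constr}

In view of comment (2), only the lower bound has to be proved. Fix a large number $D$,
comparable to $K$, and put
\[
\delta=D^{-12},\qquad T=C(\log D)^2,\qquad R=D/(1+T),
\]
with $C$ such that $|F''|\le T/2$ in \eqref{e:F}. A further parameter $\theta$,
comparable to $\sqrt\kappa$, tends to zero with $D$ fixed. We set
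$\ell=\lfloor\theta^{-1/4}\rfloor$, and write $O_D(\cdot)$ when constants may depend on $D$.

\subsection{Mixers}
A \emph{motion} is the flow of a divergence-free field of finite cost. The cost does not
depend on the parametrization of time, so we may pause a motion and insert another one.

A \emph{drop} is a rectangle parallel to the axes, whose upper half contains one fluid and
whose lower half contains the other. Vertical cuts divide a drop into drops. By
Lemma~\ref{l:exchange}, a drop can be exchanged with another rectangle of the same area,
or distributed among many rectangles, while all other points return to their places. The
\emph{central drop} of a square $G$ is a drop concentric with $G$, of area $\theta^2|G|$,
whose width is $R$ times its height. A \emph{cell} is a set in which each fluid has
proportion at least $\theta^2/2$.

Let $Q=[0,1]^2$. Consider a shear $(U(t,x_2),0)$, $0\le t\le D$, with $U$ nondecreasing in
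$x_2$, equal to $0$ for $x_2\le0$ and to $1$ for $x_2\ge1$. Let $Q_t$ be the image of $Q$
under its flow. The cost of the shear inside $Q_t$ is exactly $D$.

A \emph{$(W,e,r)$-mixer} is a motion whose velocity agrees with such a shear outside a
compact subset of the interior of $Q_t$. It may be interrupted finitely many times by
motions supported in sets of diameter $O_D(1)$, whose final maps are the identity outside
$Q_t$. We require that:
\begin{enumerate}[label=(\alph*)]
\item the cost inside $Q_t$, plus the cost of the interruptions, is at most $D+W$;
\item if $Q$ initially contains its central drop, then at the end $Q_D$ contains disjoint
cells of diameter at most $r$ and total area at least $1-e$.
\end{enumerate}
The uniform shear is a $(0,0,D+2)$-mixer, with the single cell $Q_D$.

\begin{proposition}\label{p:step}
Let $\theta$ be small, depending only on $D$. If there is a $(W,e,r)$-mixer with $W\le D$,
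then there is a
\[
\big(W+C\ell\theta/R,\ e+C\delta\ell\theta,\ 2^{-\ell}r\big)\text{-mixer},
\]
where $C$ is absolute.
\end{proposition}

The next four subsections prove this proposition.

\subsection{Replacing a shear by mixers}
Let $O_\varphi$ be the rotation by the angle $\varphi$, and let
$\Sigma_\varphi=O_\varphi(e_1\otimes e_2)O_\varphi^{-1}$ be the unit shear in that direction.
Put $P=\lceil\theta^{-2}\rceil$ and $\eta=1/P$.

\begin{lemma}\label{l:insert}
Assume that a $(W,e,r)$-mixer exists, with $W\le D$. Let $u$ be divergence free and smooth
in space near a trajectory $z(t)$. Suppose that
\[
\nabla u(t,z(t))=\omega(t)\Sigma_{\varphi(t)}+B(t),\qquad\omega\ge0,\quad\textstyle\int\omega\,dt\le D,
\]
with $\varphi$ continuous and $\varphi(0)=0$. Suppose also that, for some $\zeta>0$,
\[
E:=\int|B|\,dt+\Var\varphi=O_D(1),\qquad
\int\sup_{|x-z(t)|\le\zeta}|\nabla^2u|\,dt=O_D(1/\zeta).
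\]
Let $G$ be the square with center $z(0)$ and side $l=\eta^{10}\zeta$. Divide it into squares of
side $\sigma=\eta^{10}l$, and assume that each contains its central drop when $G$ starts to move.

Then the motion can be modified inside the image of $G$, with interruptions as above, at an
additional cost of at most $(W+CE+O_D(\eta))|G|$. The final image of $G$ then contains disjoint
cells of diameter at most $2\sigma r$ and total area at least
\[
\Big(\frac1D\int\omega\,dt-e-O_D(\eta)\Big)|G| .
\]
\end{lemma}

\begin{proof}
We first define a motion of the whole plane, in coordinates $y$ given by
$x=z(t)+\sigma L(t)y$. Here $\det L=1$ and $L(0)=I$. In these coordinates the small squares are
unit squares, arranged in rows. We number the rows according to their height.

Divide time into stages, during each of which $\int\omega$ increases by $D/P$. In stage $i$
apply the shear $U$ of the mixer to every row whose number is congruent to $i$ modulo $P$,
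running the clock of the mixer at speed $P\omega$. The other rows are translated. The resulting
velocity differs from $\omega\Sigma_0y$ by $O(P\omega)$. Let
\[
\dot L=(\omega\Sigma_\varphi+B)L-\omega L\Sigma_0 .
\]
Then the velocity in the $x$ variable differs from the affine part of $u$ at $z(t)$ by
$O(\sigma P\omega)$. As long as $|L-O_\varphi|\le\eta$, we have $|\dot L|\lesssim|B|+\eta\omega$.

Whenever $|L-O_\varphi|$ reaches $\eta$, we pause and reset $L$ to $O_\varphi$, as follows. The
unit shears in the directions $e_1$, $e_2$, $e_1+e_2$ span the trace-free matrices. Hence
$L^{-1}O_\varphi$ is a product of three matrices $I+\alpha\Sigma$, where $|\alpha|\lesssim\eta$ and
$\Sigma$ is one of these shears. For each factor, move $L$ along $L(I+\tau\alpha\Sigma)$,
$0\le\tau\le1$. Meanwhile move $y$ by the piecewise constant shear which approximates
$-\alpha\Sigma y$ and takes values in the integer multiples of $Pe_1$, $Pe_2$ or $P(e_1+e_2)$,
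respectively. In the $x$ variable the velocity is $O(\sigma P)$, and the mean cost per unit area
is $O(\eta)$. In the $y$ variable, a square that meets no jump line is translated, and its row
number modulo $P$ is unchanged.

There are $\lesssim E/\eta+D$ resets. The image of $G$ has diameter $O_D(l)$, and the small
squares keep diameter $O_D(\sigma)$ until they are cut. Altogether $O_D(l/(P\sigma)+1/\eta)$ jump
lines cross the image of $G$, so only a fraction $O_D(\eta)$ of the small squares is ever cut.
In every uncut square of the concentric square $(1-3\eta)G$ whose stage is completed, we replace
the shear $U$ by the mixer. This produces the required cells.

Let $v$ be the velocity so obtained. Since $L$ stays within $O(\eta)$ of a rotation, the cost of
$v$ in the image of $G$, with the interruptions of the mixers, is at most
\[
\Big(\int\omega\,dt+W+CE+O_D(\eta)\Big)|G| .
\]
The cost of $u$ there is at least $(\int\omega\,dt-E-O_D(\eta))|G|$.

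It remains to join $v$ to $u$. Before the mixers are inserted we have, near the image of $G$,
\[
\int\sup|v-u|\,dt=O_D\big(\sigma P/\eta+l^2/\zeta\big)=O_D(\eta^8l).
\]
Take a cut-off equal to $1$ on $(1-2\eta)G$ and supported in $(1-\eta)G$, and transport it by the
affine part of $u$. By Gr\"onwall's lemma, its support stays in the image of $G$ under the flow
of $u$, and the squares that contain mixers stay where it equals $1$. Use it to interpolate
between the stream functions of $v$ and $u$, normalized to agree at a point outside the mixers.
The terms containing derivatives of the cut-off cost $O_D(\eta^6)|G|$. The costs of $u$ and $v$
in the transition region are $O_D(\eta)|G|$.
\end{proof}

\subsection{A geometric construction}\label{ss:geom}
We now define the field $u$ to which Lemma~\ref{l:insert} will be applied. To describe it we
divide the horizontal coordinate and the time by $R$, so that time runs over $[0,1+T]$. Areas
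and costs still refer to the original variables. If a stream function in the new variables has
a Hessian of the form \eqref{e:hess}, then in the original variables
$\nabla u=\omega\Sigma_\varphi+B$, where along each trajectory
\begin{equation}\label{e:rescale}
\int\omega=R\int\Psi_{22},\qquad\tan\varphi=\frac pR,\qquad
\int|B|\le\frac1R\int\big(p^2\Psi_{22}+|b|\big).
\end{equation}
The factors $1/R$ are the source of the gain.

A \emph{parallelogram} of size $y$ with top vertex $x^0$ is the set
\[
\big\{x^0+y\alpha_1(\tfrac13,-1)+y\alpha_2(\tfrac23,-1):\ \alpha\in[0,1]^2\big\}.
\]
Let $\gamma=\theta^{1/2}$. In the coordinates $\alpha$, its four \emph{children} are the squares of
side $1/2-2\gamma$ concentric with the four quadrants. The remainder is its \emph{margin}, which
contains the three \emph{tracks}
\[
[\gamma,\tfrac12]\times\{\tfrac\gamma2\},\qquad\{\tfrac\gamma2\}\times[\gamma,\tfrac12],\qquad
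\{\tfrac12\}\times[\gamma,\tfrac12].
\]
Up to gaps of length $O(\gamma)$, the tracks lead from the top vertex to the top vertices of the
children.

Choose finitely many disjoint parallelograms of equal size in the interior of $Q$, depending only
on $D$, which cover all but area $R^{-3}$. Take their descendants for $\ell$ generations, and call
those of the last generation \emph{leaves}. The margins have total area $O(\ell\gamma)$, which tends
to zero. To a track in a parallelogram of size $y$ we attach the length $h=C\theta y$. The
neighborhoods of width $O_D(h)$ of all tracks are disjoint, because they lie in the margins and
$\theta\ll\gamma$. The neighborhoods of width $h$ have total area $O(\ell\theta)$.

\smallskip
\emph{First phase.} Let $\zeta=\theta^42^{-\ell}$. A layer with velocity
$(a'((x_2-x_2^*(t))/\zeta),0)$ descends with unit speed from $x_2^*=1-10\zeta$ to $x_2^*=10\zeta$.
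It stays there until time $1$. While it crosses a track with direction $(c,-1)$, we replace it near
the crossing point by the flow of Section~\ref{s:carrier}, with parameter $\zeta/h$, dilated by the
factor $h$. The content of the pocket is then translated from one end of the track to the other.

\smallskip
\emph{Second phase.} For $0\le\tau\le T$ we apply the uniform shear in $0\le x_2\le1$, with a
correction for each track. After the layer has passed, the value $\xi$ of $\Psi$ on the fluid near
the track is an affine function of the position. Transported by the uniform shear, this function is
\[
\xi=\big((1-c+\tau)x_2-x_1\big)/h+\text{const}.
\]
Near the image of the track we use the stream function
\[
\frac{x_2^2}2-\frac{h^2}{T(1-c+\tau)^2}\,F(\xi)\,\chi_*(x_2).
\]
Here $\chi_*$ is a cut-off at scale $h$ of the range of heights of the track. The corrections have
disjoint supports. Where $\chi_*=1$, the quantity $\xi$ is conserved and
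$\Psi_{22}=1-F''(\xi)/T\ge1/2$. There \eqref{e:hess} holds with
\[
\sup|p|+\Var p+\int(p^2\Psi_{22}+|b|)\,d\tau\lesssim|F''(\xi)| .
\]
The vertical displacement during this phase is $O_D(h)$.

\smallskip
The stream function of $u$ differs from that of a shear $U$ by compactly supported terms. Hence the
integral of $R\Psi_{22}$ over $Q_t$ and over time is exactly $D$. The regions where $\chi_*$ varies
cost $O_D(\ell\theta^2)$. By \eqref{e:rescale}, Lemma~\ref{l:carrier}(i) and \eqref{e:F}, the cost of
$u$ inside $Q_t$ is therefore at most
\begin{equation}\label{e:macro}
D+C\ell\theta/R .
\end{equation}

\subsection{Insertion of the mixers}
Near each top vertex and each end of a track we reserve a bounded number of \emph{waiting places}.
These are squares of side $h$ in the margin, away from the tracks, at distance $O(\gamma y)$ from that
point. We put them low enough that the layer reaches them only after it has reached the next track
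or child.

Call a point of $Q$ \emph{bad} in each of the following cases:
\begin{itemize}
\item it is within distance $C(D)h$ of an end of a track or of a waiting place;
\item it is within distance $\theta^2$ of $\partial Q$ or of the central drop;
\item it lies next to a track and has $|\xi-\xi_0|<\delta$.
\end{itemize}
The bad points have area $\lesssim\delta\ell\theta+O_D(\ell\theta^2)\lesssim\delta\ell\theta$.

By Lemma~\ref{l:carrier}(ii), any other point near a track completes its passage around the pocket
while the modified flow is acting. In the second phase it stays where $\chi_*=1$. Its total shear is
therefore
\[
\int\omega=R\big(\Gamma(\xi)+T-F''(\xi)\big)=D+R\big(\Gamma-1-F''\big)(\xi).
\]
Away from the tracks, $\int\omega=D$ and $E=0$. If $\int\omega>D$, we move the surplus into $B$. We make
$\varphi$ continuous by interpolating it during a pause between the phases. Integrating over the points
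that are not bad, we obtain from Lemma~\ref{l:carrier}, \eqref{e:F} and \eqref{e:rescale}
\begin{equation}\label{e:totals}
\int E\,dx\lesssim\ell\theta\Big(\frac1R+R\delta\Big)\lesssim\frac{\ell\theta}R,\qquad
\int\Big(1-\frac1D\int\omega\Big)dx\lesssim\delta\ell\theta .
\end{equation}

These points satisfy the hypotheses of Lemma~\ref{l:insert}. Indeed $E=O_D(1)$ by
Lemma~\ref{l:carrier}(ii) and (iii). Where the layer has thickness comparable to $\zeta'\ge\zeta$, it
is crossed in time $O_D(\zeta')$ and $|\nabla^2u|=O_D(\zeta'^{-2})$. In the second phase
$|\nabla^2u|=O_D(1/h)$.

Take a grid of mesh $l$ in the original variables, and apply Lemma~\ref{l:insert} to every square whose
center lies in $Q$ and is not bad. By averaging over translations of the grid, we may assume that the
bound on the bad set and \eqref{e:totals} hold for the corresponding sums over the centers. The
additional cost is at most $W+C\ell\theta/R$. The cells have total area at least $1-e-C\delta\ell\theta$
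and diameter at most $2\sigma r\le2^{-\ell}r$.

\subsection{Delivery of the drops}
We still have to give each square of side $\sigma$ its central drop before the layer reaches it. The
central drop of $Q$ is large enough to supply all of them.

The grid squares that are not contained in a leaf have area at most $2R^{-3}$. We serve them at time zero
by Lemma~\ref{l:exchange}(ii). Since $|\log\sigma|\lesssim\ell$, this costs
\[
\lesssim(R\cdot\theta^2R^{-3})^{1/2}\ell+O_D(\theta)\lesssim\ell\theta/R .
\]

To each parallelogram we assign a drop with exactly the area needed by the grid squares in its leaves. It
fits into a pocket or a waiting place, if the constant in the definition of $h$ is large. The drops of the
first generation are put near the top vertices at time zero, at cost $O_D(\theta)$.

When the layer reaches the top vertex of a parallelogram, we cut its drop into the drops of its children.
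The drop of the top child is already close to its destination. The others travel in the pockets along the
tracks. We use Lemma~\ref{l:exchange}(i) to move drops into and out of pockets and waiting places. These
exchanges involve only bad points. They move rectangles of diameter $O_D(\theta y)$ over distances
$O_D(\gamma y)$, so their total cost is $O_D(\ell\theta\gamma)$.

When the drop of a leaf arrives, the leaf is still at rest below the layer. We distribute the drop at once
by Lemma~\ref{l:exchange}(ii). The ratio of the size of a leaf to $\sigma$ is at most a fixed power of
$1/\theta$, so the total cost is $O_D(\theta|\log\theta|)$.

For small $\theta$ all these costs are $\lesssim\ell\theta/R$. Together with \eqref{e:macro} and the previous
subsection, this proves Proposition~\ref{p:step}.\hfill\qed

\subsection{Conclusion}
Starting from the uniform shear, apply Proposition~\ref{p:step} $\lfloor DR/(C\ell\theta)\rfloor$ times. We get a
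mixer with $W\le D$, $e\le D^{-10}$ and $r\le\exp(-cDR/\theta)$. Given a small $\eps$, choose $\theta=C'DR/N$,
with $C'$ so large that $r\le\eps/100$.

Tile the torus by equal squares, of side at most $D^{-10}$ and small in terms of $D$. We arrange that one row is
centered on the interface $x_2=0$, and keep this row at rest. It supplies the central drops of all the other
squares, at cost $O_D(\theta)$. Run the mixer in those squares, and cancel the total slip by a jump along the
boundary of the resting row. The cost is $O(D)$.

Now take a grid of mesh between $\eps/8$ and $\eps/4$. If at least half of a grid square is covered by cells, then
every ball of radius $\eps$ centered in it contains a proportion $\gtrsim\theta^2$ of each fluid. The other grid
squares have total area $\lesssim D^{-10}$. To treat them, fix an untouched square $G_0$ of side $4\theta$, centered
on the interface in the resting row. Using the right half of $G_0$, place a square drop of relative area $\theta^2$
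at the center of each remaining grid square that does not meet $G_0$. By Lemma~\ref{l:exchange}(ii) this costs
$\lesssim\theta D^{-5}N\lesssim1$.

The two left quadrants of $G_0$ still contain the two pure fluids. Cut $G_0$ into $16$ squares and permute them so
that each quadrant receives one square from every quadrant. Repeat inside each quadrant, $O(N)$ times. This mixes
$G_0$ to scale $\eps/100$ with a fixed proportion, at cost $O(\theta^2N)=o(1)$.

We have mixed to scale $\eps$, at cost $O(D)$, with proportion
\[
\kappa\gtrsim\theta^2\gtrsim\frac{D^4}{N^2(\log D)^4}.
\]
Mollifying the field does not increase its cost, and by the stability theorem of \cite{A} it changes
$\rho(1,\cdot)$ arbitrarily little in $L^1$. Taking $D=K/C$ gives the lower bound in
Theorem~\ref{t:main}.\hfill\qed

\section{Proof of Theorem~\ref{t:reg}}\label{s:reg}

By approximation we may assume that $u$ is smooth in space and constant on equal time intervals. We may also assume
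that $\lambda$, and hence $N$, is large. Put
\[
S=\sqrt\lambda,\qquad\kappa=\lambda^2/N^2,\qquad J=\lceil\log_2S\rceil,\qquad n=\lceil\log_2N\rceil .
\]
Let $Y$ be the set of points $x$ with $\fint_{B(x,\eps)}\rho(1,\cdot)>\kappa$. We shall prove that
\begin{equation}\label{e:goal}
|Y|\le|A|+CKJ^2/S+C\Per(A)\eps^{1/4}.
\end{equation}
This suffices. Indeed, let $A_1=\{\rho(1,\cdot)=1\}$. Covering the torus by squares of diameter less than $\eps$ shows
that $|A_1\setminus Y|\lesssim\kappa$. Since $|A_1|=|A|$, \eqref{e:goal} bounds the measure of $Y\setminus A_1$, which
is the part of $\{\osc_\eps>\lambda/N\}$ outside $A_1$. For the other part, interchange the two fluids.

\subsection{An equation with absorption}
We discard a small amount of the fluid $A$, at a rate proportional to $|\nabla u|$. The gradient at a point $z$ is
charged to the nearest fluid that is still present. Let $g(0,\cdot)=\mathbf 1_A$ and
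\[
\partial_tg+u\cdot\nabla g=-\varsigma,\qquad
\varsigma(t,x)=\frac\kappa S\int|\nabla u(t,z)|\,\pi_{t,z}(x)\,dz,
\]
where
\[
\pi_{t,z}(x)=\frac{g(t,x)(|x-z|+\eps)^{-4}}{1+\int g(t,x')(|x'-z|+\eps)^{-4}\,dx'} .
\]
In Lagrangian coordinates this is an ordinary differential equation in $L^\infty$, with a Lipschitz right-hand side.
Its solution satisfies
\begin{equation}\label{e:absorbed}
0\le g\le\rho,\qquad\int(\rho-g)(1,x)\,dx\le\kappa K/S .
\end{equation}

Let $d(t,z)\in(0,\infty]$ be the least radius of a ball centered at $z$ on which $\pi_{t,z}$ has mass at least $1/2$.
The kernel has mass $O(d^{-2})$ outside a ball of radius $d$. Hence, for $\eps\le r\le\sqrt\eps$,
\begin{equation}\label{e:near}
\int_{B(z,20r)}g\ge N^{-2}r^2\quad\Longrightarrow\quad d(t,z)\le CNr .
\end{equation}
We call $(t,z)$ \emph{idle at scale $r$} if $r/S<d(t,z)\le CNr$. Each point is idle at $O(n)$ dyadic scales only.

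\subsection{The excess and closed level curves}
Let $\beta_i$ be the uniform probability density on the disc of radius $2^{-i}$, and let
$\eta_i=\beta_i*\beta_{i+1}*\cdots$. Consider the integers $j$ with $\eps2^n\le2^{-j}\le\sqrt\eps$. Their number is
comparable to $N$.

For such $j$ put $w=u*\eta_{j+6n}$. Let $\psi$ be a local stream function of $w$, and let $H=\nabla^2\psi$. Set
$\Phi(H)=|H|+|H|_*$, where $|H|_*$ is the sum of the moduli of the eigenvalues. With
$\vartheta=\beta_{j-6}*\cdots*\beta_{j+6n-1}$, define
\[
\Delta_j(t)=\int_{\T^2}\big(\vartheta*\Phi(H)-\Phi(\vartheta*H)\big)\,dx .
\]
By convexity, the integral of $\Phi$ for the field $u*\eta_i$ is nondecreasing in $i$, and $\Delta_j$ is its increment
from $i=j-6$ to $i=j+6n$. Therefore
\begin{equation}\label{e:excess}
\sum_j\int_0^1\Delta_j\,dt\lesssim Kn .
\end{equation}

Fix $t$. In each dyadic square $Q$ of side $2^{-j}$, choose a point $z_Q$ at which the integrand of $\Delta_j$ does not
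exceed its mean over $Q$. Choose orthonormal axes and the sign of $\psi$ so that $\vartheta*H(z_Q)$ is a nonnegative
multiple of ${\rm diag}(\alpha_1,\alpha_2)$, with $\alpha_1^2+\alpha_2^2=1$ and $\alpha_2\ge|\alpha_1|$. Let
$\iota=\pm1$ be the sign of $\alpha_1$, and set
\[
\ex=\big(|H|-\alpha_1\psi_{11}-\alpha_2\psi_{22}\big)+\big(|H|_*-\iota\psi_{11}-\psi_{22}\big).
\]
Both brackets are nonnegative, and $\vartheta*\ex(z_Q)$ is the integrand of $\Delta_j$ at $z_Q$. Let
$B_Q=B(z_Q,20\cdot2^{-j})$. Since $\vartheta\gtrsim4^j$ on a ball of this radius,
\begin{equation}\label{e:local}
\sum_Q\int_{B_Q}\ex\lesssim\Delta_j .
\end{equation}
We have $|H-|H|\,{\rm diag}(\alpha_1,\alpha_2)|^2\le2|H|\ex$ and $|H|_*\ge|\psi_{11}|+|\psi_{22}|$. These give the
pointwise inequalities
\begin{equation}\label{e:pointwise}
\psi_{12}^2\le|H|\ex,\qquad|H|\le2\psi_{22}+6\ex,\qquad|\psi_{11}|\le\iota\psi_{11}+\ex .
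\end{equation}

The next lemma is the counterpart of the factor $1/R$ in \eqref{e:rescale}.

\begin{lemma}\label{l:loops}
Let $R\ge1$ and $f=\partial_2\psi\pm R\,\partial_1\psi$. Let $a_\gamma$ denote the area enclosed by a closed curve
$\gamma$. Then
\[
\int_\R\sum_\gamma\sqrt{a_\gamma}\;db\lesssim R^{3/2}\int_{B_Q}\ex ,
\]
where the sum is over the closed components $\gamma\subset B_Q$ of $\{f=b\}$.
\end{lemma}

\begin{proof}
Let $b$ be a regular value. Integrate along $\gamma$ with respect to $ds/|\nabla f|$, and put $E=\int_\gamma\ex$. Since
$\gamma$ is closed, $\int_\gamma\nabla f=0$. By \eqref{e:pointwise}, $\partial_2f\ge|H|/4-4R^2\ex$. Hence
$\int_\gamma|H|\lesssim R^2E$, and then $\int_\gamma|\psi_{12}|\lesssim RE$. From $\int_\gamma\partial_1f=0$ we get
$|\int_\gamma\psi_{11}|\lesssim E$, and so $\int_\gamma|\psi_{11}|\lesssim E$.

The width of $\gamma$ is thus at most $\int_\gamma|\partial_2f|\lesssim R^2E$. Its height is at most
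$\int_\gamma|\partial_1f|\lesssim RE$. So $a_\gamma\lesssim R^3E^2$, and the coarea formula concludes the proof.
\end{proof}

\subsection{Choice of a scale and of a trajectory}
Choose $j$ at random in the above range, and $r$ at random among $2^{-j-1},\dots,2^{-j-n}$. Let $X(t)$ be the trajectory,
starting from a random point, of the field obtained by averaging $w$ over discs of radius $r/4$. All choices are uniform.
The averaged field is divergence free, so for given $j$ and $r$ the point $X(t)$ is uniformly distributed.

From now on we work in the frame of $X(t)$, and divide lengths and velocities by $r$. In particular $w$ has mean zero on
$B_{1/4}$. At each time we use the axes and the function $\ex$ of the square $Q$ containing $X(t)$.

Let $0\le k\le J$ and $R=2^k$. Call a closed level curve of $f=\partial_2\psi\pm R\,\partial_1\psi$ in $B_{10}$
\emph{small} if it encloses an area at most $R\kappa/S^2$, and \emph{large} otherwise. Define
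\begin{align*}
V_k&=R^{-1}\sum_\pm\big|\{b:\ \{f=b\}\text{ contains a large curve}\}\big|,\\
F_k(z)&=R^{-1}\sum_\pm\big|\{b:\ \{f=b\}\text{ contains a small curve enclosing }z\}\big|,\\
\delta&=S\int_{B_{10}}\big(|\psi_{12}|+\ex\big).
\end{align*}

\begin{lemma}\label{l:good}
The time integral of each of the following quantities has expectation $\lesssim K/S$:
\begin{gather*}
V_k,\qquad\frac{S^2}{2^k\kappa}\int_{B_{10}}F_k,\qquad\delta,\qquad\frac1S\int_{B_{10}}|H|,\\
\frac{S^2}\kappa\int_{B_{10}}|u-w|,\qquad\int_{B_{10}\cap\{\text{\rm idle at scale }r\}}|\nabla u| .
\end{gather*}
\end{lemma}

\begin{proof}
We compute in the original variables. A curve $\gamma$ is large exactly when
$r<r_\gamma:=S\sqrt{a_\gamma/(R\kappa)}$. It is contained in $B(X(t),10r)$ with probability $O(r^2)$. Per unit level, it
contributes $1/(Rr)$ to $V_k$ if it is large, and $a_\gamma/(Rr^3)$ to $\int F_k$ if it is small. Summed over dyadic $r$,
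its expected contributions are $O(r_\gamma/R)$ and $O(a_\gamma/(Rr_\gamma))$. By Lemma~\ref{l:loops}, \eqref{e:local} and
\eqref{e:excess},
\[
\E\int V_k\,dt\lesssim\frac S{\sqrt\kappa}\,\frac KN=\frac KS,\qquad
\E\iint F_k\lesssim\frac{R\sqrt\kappa}S\,\frac KN=\frac{R\kappa}{S^2}\,\frac KS .
\]

Next, $\E\iint|H|\lesssim K$ and $\E\iint\ex\lesssim Kn/N$. By \eqref{e:pointwise} and the Cauchy--Schwarz inequality,
$\E\int\delta\lesssim SK\sqrt{n/N}$. This is $\lesssim K/S$ by the upper bound on $\lambda$. Finally
$\E\iint|u-w|\lesssim KN^{-5}$, and the idle part of $|\nabla u|$ has expectation $\lesssim Kn/N$.
\end{proof}

We divide time into steps of length $\tau$ on which $u$ is constant, and freeze all these quantities at the beginning of
each step. Lemma~\ref{l:good} is unaffected. We take $\tau$ so small, depending on $u$ and all other parameters, that
errors $O(\tau^2)$ per step are negligible.

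Let $c_0$ be a small absolute constant. We call the random choice \emph{good} if all the time integrals in
Lemma~\ref{l:good} are at most $c_0/J$, and if $\int_{B_{10}}g(0,\cdot)\le N^{-2}$. The expectation of the last integral on
the event $X(0)\notin A$ is $\lesssim\sqrt\eps\Per(A)$. By Markov's inequality,
\begin{equation}\label{e:prob}
{\rm Prob}(\text{not good})\le|A|+CKJ^2/S+C\Per(A)\eps^{1/4}.
\end{equation}

\subsection{Bounds on the velocity}
Fix a time. Let $\mu$ be the projection onto the $x_2$ axis of the measure $|H|\,dx$ on $[-4,4]^2$. Put
$q(h)=\mu([0,h+1/S])$ for $h\ge0$, and $q(h)=\mu([h-1/S,0])$ for $h<0$. Put also
\[
V=\delta+\int_{B_{1/2}}|H|+\sum_{k=0}^JV_k .
\]
For a convex set $\Omega$, let $\ell_\Omega(h)$ be the length of its horizontal chord at height $h$.

\begin{lemma}\label{l:velocity}
For every convex $\Omega\subset B_2$,
\begin{equation}\label{e:chord}
\int\ell_\Omega\,d\mu\lesssim\int_{\Omega+B_{1/S}}|H|+\delta .
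\end{equation}
For every $z\in B_2$ and $0\le k\le J$,
\begin{equation}\label{e:velocity}
|w_1(z)|\lesssim q(z_2)+V+F_0(z),\qquad|w_2(z)|\lesssim2^{-k}q(z_2)+V+F_k(z).
\end{equation}
\end{lemma}

\begin{proof}
For a compactly supported function $Z$ we have
\begin{equation}\label{e:parts}
\int\partial_1Z\,\psi_{22}=\int\partial_2Z\,\psi_{12},\qquad\int\partial_2Z\,\psi_{11}=\int\partial_1Z\,\psi_{12}.
\end{equation}
Let $\phi=(1-S\dist(\cdot,\Omega))_+$. Let $\chi(x_1)$ be a probability density on $(-5,5)$, bounded below on $[-4,4]$. Use
the first identity with $\partial_1Z=\phi-\chi\int\phi\,dx_1$. Since $|\partial_2Z|\lesssim S$, the second inequality in
\eqref{e:pointwise} gives \eqref{e:chord}. In particular $\mu([-1/4,1/4])\lesssim V$.

Let $I\subset[-3,3]$ be an interval of length $1/S$. In the second identity let $Z$ be the product of a cut-off of $[-3,3]$
in $x_1$ and a function of $x_2$. The derivative of the latter is a cut-off of $I$, minus a fixed bump on $[-1/4,1/4]$
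normalized to have the same mass. The third inequality in \eqref{e:pointwise} then gives
\begin{equation}\label{e:strip}
\int_{[-3,3]\times I}|\psi_{11}|\lesssim V/S .
\end{equation}

Suppose that $z_2\ge0$; the other case is symmetric. We surround $z$ by a rectangle with vertical sides in $2<|x_1|<3$,
bottom side in $-1/4<x_2<0$, and top side in $z_2<x_2<z_2+1/S$. By Fubini's theorem and \eqref{e:strip}, we can choose it so
that along its boundary the variation of $\partial_1\psi$ is $\lesssim V$, and that of $\partial_2\psi$ is
$\lesssim q(z_2)+V$. Since $w$ has mean zero on $B_{1/4}$, Poincar\'e's inequality in the central strip lets us also require
that $|w|$ have mean $\lesssim V$ on the bottom side.

Hence, for $R=2^k$, both functions $f$ satisfy $|f|\le M:=C(q(z_2)+RV)$ on the boundary. If $|f(z)|>M$, then for almost every
$b\in(M,|f(z)|)$ a closed level curve on which $|f|=b$ encloses $z$. Thus $|f(z)|\le M+RV_k+RF_k(z)$. Subtracting the two
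functions $f$ gives the bound on $w_2$. Adding them, for $k=0$, gives the bound on $w_1$.
\end{proof}

\subsection{A convex barrier}

\begin{proposition}\label{p:barrier}
For a good choice, $\int_{B_{1/2}}g(1,\cdot)\lesssim\kappa/S$.
\end{proposition}

\begin{proof}
Let $t_0$ be the last time of the partition at which $\int_{B_{10}}g\le2N^{-2}=2\kappa/S^4$. We may assume that $t_0<1$. By
\eqref{e:near}, after time $t_0$ every point of $B_2$ is either idle or has $d\le1/S$ in the present units.

We define decreasing closed convex sets $\Omega$, starting from the closed unit disc at time $t_0$. We continue as long as
$\Omega\supset B_{1/2}$. Put $a_k=10(k+1)/S$ and
\[
\phi_k=\min\big\{1,\ S(a_k-\dist(\cdot,\Omega))_+\big\},\qquad
\nu_k=\iint_{\Omega+B_{a_k-5/S}}|H| ,
\]
where the time integral extends over the steps that are performed. We shall bound the loss of area by the $\nu_k$, and the
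$\nu_k$ by the amount of $g$ that enters.

\smallskip
\emph{One step.} Let $h^*$ be the height of the top of $\Omega$. For $h\ge0$ put $h'=h-a_k-2/S$, and define
\[
p_{h,k}(z)=\Big(1+\frac{z_2-h'}{h^*-h'}\Big)_+\quad\text{if }h'\le h^*-1/S,\qquad p_{h,k}=0\quad\text{otherwise}.
\]
For $h<0$ use the symmetric definition at the bottom of $\Omega$. The function $P_k=\int p_{h,k}\,d\mu(h)$ is convex and
Lipschitz, and
\begin{equation}\label{e:majorant}
q(z_2)\le P_k(z')\qquad\text{if }z'\in\Omega\text{ and }|z-z'|\le a_k .
\end{equation}
Let $W_1=C(P_J+V)$ and $W_2=C(\sum_k2^{-k}P_k+V)$, with $C$ the constant in \eqref{e:velocity}. The next set is
\[
\Omega'=\big\{z:\ z+\tau\,[-W_1(z),W_1(z)]\times[-W_2(z),W_2(z)]\subset\Omega\big\}.
\]
It is convex, because each half-plane containing $\Omega$ imposes a convex constraint on $z$.

\smallskip
\emph{Loss of area.} Since $B_{1/2}\subset\Omega\subset\overline B_1$, the part of $\Omega$ above a height $h\ge-1/4$ has diameter
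$\lesssim\ell_\Omega(h)$. To see this, join any of its points to $B_{1/4}$. As $\ell_\Omega$ is concave, the cap
$\Omega\cap\{p_{h,k}>0\}$ has width $\lesssim\ell_\Omega(h')$. Its height is at most $2(h^*-h')\lesssim\ell_\Omega(h)+J/S$. Moreover
$p_{h,k}\le2$ on $\Omega$.

If $z\in\Omega\setminus\Omega'$, then one of the four points $z\pm2\tau W_i(z)e_i$ lies outside $\Omega$. Integrating over horizontal
and vertical chords, we find
\[
\frac{|\Omega\setminus\Omega'|}\tau\lesssim V+\int\Big(\ell_\Omega(h)+\frac JS\Big)d\mu(h)
+\sum_{k=0}^J2^{-k}\int\ell_\Omega(h')\,d\mu(h).
\]
Apply \eqref{e:chord} to $\Omega$ and to its vertical translates by $\pm(a_k+2/S)$. For a good choice, the total loss of area is then
\begin{equation}\label{e:loss}
\lesssim c_0+\nu_0+\sum_{k=0}^J2^{-k}\nu_{k+1}.
\end{equation}

\smallskip
\emph{Inflow.} Let $\phi_k'$ be the cut-off associated with $\Omega'$. Suppose that $\phi_k'(z)>0$, and let $z'$ be the point of
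$\Omega'$ nearest to $z$. By \eqref{e:velocity} and \eqref{e:majorant}, we can write
\[
w(z)=v+O\big(F_0(z)+F_k(z)\big)\qquad\text{with }|v_i|\le W_i(z').
\]
Then $z'-\tau v\in\Omega$, so $\dist(z-\tau v,\Omega)\le\dist(z,\Omega')$. Let $z^-$ be the position, at the beginning of the step, of
the particle that ends the step at $z$. It follows that
\[
\phi_k'(z)\le\phi_k(z^-)+CS\tau\big(F_0+F_k+|u-w|\big)(z)+O(\tau^2).
\]
Multiply by $g\le1$, integrate, and sum over the steps. With $g$ and $\phi_k$ in the first term taken after the last step, we obtain
for $0\le k\le J$
\begin{equation}\label{e:inflow}
\int\phi_kg+\iint\phi_k\varsigma\lesssim\frac\kappa{S^4}+\frac{c_0}J\,\frac{2^k\kappa}S\lesssim\frac{c_0}J\,\frac{2^k\kappa}S .
\end{equation}

If a point of $\Omega+B_{a_k-3/S}$ is not idle, then $\pi_{t,z}$ gives mass at least $1/2$ to $\{\phi_k=1\}$. Also, $|H|$ is bounded by
a mollification of $|\nabla u|$ at a scale smaller than $1/S$. Therefore
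\[
\nu_k\le\frac{2S}\kappa\iint\phi_k\varsigma+\frac{2c_0}J\lesssim\frac{c_02^k}J\qquad(0\le k\le J).
\]
The same bound holds for $k=J+1$, since $\iint_{B_{10}}|H|\le c_0S/J$.

By \eqref{e:loss}, the total loss of area is $O(c_0)$. For small $c_0$, a convex subset of the unit disc that omits so little area
contains $B_{1/2}$. The construction therefore reaches time $1$, and \eqref{e:inflow} with $k=0$ proves the proposition.
\end{proof}

\subsection{Conclusion}
Return to the original variables. Let $Y'$ be the set of points $x$ with $\fint_{B(x,\eps)}g(1,\cdot)>\kappa/2$. By \eqref{e:absorbed},
$|Y\setminus Y'|\le2K/S$.

For a good choice with $r\ge4\eps$, Proposition~\ref{p:barrier} and Markov's inequality show that $Y'$ occupies a fraction $O(1/S)$ of
$B(X(1),r/4)$. The event $r<4\eps$ has probability $O(1/N)$. Since $X(1)$ is uniformly distributed, the expectation of that fraction is
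$|Y'|$. Hence $|Y'|\le{\rm Prob}(\text{not good})+C/S$, and \eqref{e:prob} gives \eqref{e:goal}. This completes the proof of
Theorem~\ref{t:reg}.\hfill\qed

\appendix

\section{Exchanging rectangles}\label{s:app}

All rectangles here are parallel to the axes. We identify two rectangles of equal area by the affine map whose linear part is diagonal
and positive. This map takes drops to drops. To \emph{exchange} two disjoint rectangles means to perform a motion whose final map
interchanges them in this way and is the identity elsewhere.

\begin{lemma}\label{l:exchange}
Assume that all the rectangles below lie in a set of diameter $d$.
\begin{enumerate}[label=(\roman*)]
\item Two disjoint rectangles of equal area and of diameter at most $s$ can be exchanged at cost $\lesssim sd$.
\item Consider finitely many target rectangles, of total area $a$ and with ratio of sides at most $R$, lying in distinct squares of a
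grid of mesh $\sigma\le d$. They can be exchanged with vertical slices of a rectangle of area $a$ and diameter $s$, disjoint from them,
at cost
\[
\lesssim\big(s+\sqrt{Ra}\,\log(2d/\sigma)\big)d .
\]
\end{enumerate}
The motions are supported in a set of diameter $O(d)$. The same holds on the torus, for small $s$.
\end{lemma}

\begin{proof}
(i) By using an auxiliary rectangle and three exchanges, we may assume that the rectangles are at distance at least $10s$. Cut off a
linear stream function at scale $s$. This translates one rectangle, without disturbing the other, at cost $O(s)$ per unit distance. Cut
off the stream function $x_1x_2$ at the scale of the current longer side. This turns a rectangle into a square, at cost $O(s^2)$.

In this way we make the two rectangles the end squares of a horizontal rectangle of diameter $O(s)$. Give a half turn to the long
rectangle, and then to each of its three parts. This exchanges the end squares and restores the middle part. As in \cite{B,Depauw}, a half
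turn of $[-l_1,l_1]\times[-l_2,l_2]$ is produced by a multiple of the stream function
\[
\min\{1,\max(|x_1|/l_1,|x_2|/l_2)\}^2,
\]
at cost $O(l_1^2+l_2^2)$. Finally, run the preparatory motion backwards.

(ii) Group the grid squares into dyadic squares. For a dyadic square $G$, let $a_G$ be the area of the targets in $G$. Choose a square
$I_G$ of area $a_G$ outside $G$, at a distance comparable to the side of $G$, and disjoint from the square chosen for the parent of $G$.

We exchange $I_G$ with the targets in $G$, by induction on the size of $G$. For a grid square this is (i). In general, let $G'$ be a child
of $G$. Exchange the corresponding slice of $I_G$ with $I_{G'}$, exchange $I_{G'}$ with the targets in $G'$, and repeat the first exchange.
The content of $I_{G'}$ is restored, so it does not matter what this square overlaps.

The new exchanges cost $\lesssim\sqrt{Ra_G}\,{\rm side}(G)$. By the Cauchy--Schwarz inequality, each generation costs
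$\lesssim\sqrt{Ra}\,d$. There are $O(\log(2d/\sigma))$ generations. The given rectangle is connected to the largest squares in the same way,
at cost $O(sd)$.
\end{proof}

\end{document}
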